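\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{obs}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\RR}{\mathcal R}

\begin{document}

\title[Spectral rigidity in Euler characteristic $-1$]{Closed hyperbolic surfaces of Euler characteristic $-1$ are determined by their spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hyperbolic surface of Euler characteristic $-1$, that is, of the smallest possible area, is determined up to isometry by its Laplace spectrum, and also by its length spectrum. Thus Gel'fand's conjecture is true for the connected sum of three projective planes. We attach a canonical triple of geodesics to the surface, and we recover their lengths from an explicit initial part of the lists of lengths of one-sided and two-sided geodesics.
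\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The following notation is used throughout.\\
$\HH$ the hyperbolic plane\\
$S=\HH/\Gamma$ a closed connected hyperbolic surface, orientable or not\\
$S\simeq S'$ the surfaces $S$ and $S'$ are isometric\\
\emph{geodesic} an unoriented primitive closed geodesic\\
$\ell(c)$ the length of $c$, and $[c]$ its class in $H_1(S,\F_2)$\\
$t(c)=2\cosh\frac{\ell(c)}{2}$ the \emph{trace} of a two-sided (orientation preserving) $c$\\
$t(c)=2\sinh\frac{\ell(c)}{2}$ the \emph{trace} of a one-sided (orientation reversing) $c$\\
$\T^+(S)$, $\T^-(S)$ the lists of traces of two-sided and one-sided geodesics\\
All lists and spectra are taken with multiplicities.\\

In 1962 Gel'fand \cite{Gel} conjectured that a closed hyperbolic surface is determined up to isometry by its spectrum. The main known results are these.

\begin{itemize}
\item[1)] Only finitely many closed orientable surfaces share a given spectrum \cite{M}, and a generic one is determined by it \cite{W}. Certain arithmetic surfaces are also known to be determined (see \cite{K-M}).
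\item[2)] The conjecture is false in general \cite{V}, \cite{Su}. There are orientable counterexamples in every genus $g\geq4$ (\cite{B1}, \cite{B-T}), and there are non-orientable ones \cite[\S5]{D-R}.
\item[3)] Among surfaces with geodesic boundary, the length spectrum determines the metric on the pair of pants and on the one-holed torus (\cite{H}, \cite{B-S}).
\end{itemize}

So the question is for which topological types the conjecture is true. The surfaces in 3) are not closed, and as far as we know the conjecture has not been proved for any closed topological type. The first case is the connected sum of three projective planes, which is the only closed surface with $\chi=-1$. Its hyperbolic metrics have area $2\pi$ and depend on three real parameters. Its simple curves were studied by Scharlemann \cite{Sc}, and its moduli space and systole by Gendulphe \cite{Gen}.

We prove the conjecture for this surface: \emph{a closed Riemannian manifold with the Laplace spectrum of a closed hyperbolic surface $S$ with $\chi(S)=-1$ is isometric to $S$} (Thm.~\ref{main}). By a theorem of Doyle and Rossetti \cite{D-R}, the Laplace spectrum determines $\T^+(S)$ and $\T^-(S)$ separately, so the task is to rebuild $S$ from these two lists. As in \cite{H} and \cite{B-S} (see also \cite{P}), we discard the lengths already accounted for and identify the shortest one left. The lists do not say which geodesics are simple, nor which one-sided geodesic has orientable complement, and these are the two points we have to settle. Our arguments do not cover the closed surfaces with $\chi=-2$.

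Sections \ref{s2} and \ref{s3} describe the simple geodesics and select a canonical triple of them. In section \ref{s4} we bound the geodesics which are not simple. This splits the problem into two cases, treated in sections \ref{s5} and \ref{s6}. Section \ref{s7} contains the reconstruction, the main theorem, and an explicit bound for the part of the lists which is needed. In section \ref{s8} we show that the lengths alone, without their sidedness, also determine $S$.

\section{the simple geodesics}\label{s2}

In sections \ref{s2} to \ref{s7} we assume $\chi(S)=-1$. Then $S$ is the connected sum of a torus and a projective plane. Hence there is a one-sided simple geodesic $o$ such that $S$ cut along $o$ is a one-holed torus $T$, with boundary of length $2\ell(o)$. We get $S$ back by identifying opposite points of $\partial T$. Put
$$ m=t(o). $$
The intersection form gives an orthogonal decomposition
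$$ H_1(S,\F_2)=H_1(T,\F_2)\oplus\F_2[o], \qquad [o]\cdot[o]=1, $$
and a closed curve $c$ is one-sided if and only if $[c]\cdot[o]=1$. The next proposition is contained in \cite[\S1]{Gen}; see also \cite{Sc} for its topological part. We include a proof.

\begin{prop}\label{simple}
The two-sided simple geodesics of $S$ are the simple geodesics in the interior of $T$. For each such geodesic $\alpha$ there is a one-sided simple geodesic $\alpha^*$ which is disjoint from $\alpha$, crosses $o$ once, and satisfies
\begin{equation}\label{dual}
[\alpha^*]=[\alpha]+[o], \qquad m\,t(\alpha^*)=2\,t(\alpha).
\end{equation}
Every one-sided simple geodesic other than $o$ is of the form $\alpha^*$.
\end{prop}

\begin{proof}
Cut $T$ along an interior simple geodesic $\alpha$. We get a pair of pants with two boundary components of equal length. The simple common perpendicular from $\partial T$ to itself separates these two components, and by symmetry its feet are opposite points of $\partial T$. So it closes up to a simple geodesic $\alpha^*$ of $S$. Together with the three seams, it cuts the pants into four right-angled pentagons, in which
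$$ \cosh\tfrac{\ell(\alpha)}{2}=\sinh\tfrac{\ell(\alpha^*)}{2}\,\sinh\tfrac{\ell(o)}{2}. $$
This is the second formula. The first holds because $\alpha^*$ misses $\alpha$, meets $o$ once, and has odd intersection with any curve of $T$ crossing $\alpha$ once.

Now let $c\neq o$ be a simple geodesic meeting $o$ in $n\geq1$ points. It gives $n$ disjoint essential arcs in $T$. These fall into at most three families of parallel arcs, of sizes $n_1,n_2,n_3\geq0$. Their ends appear along $\partial T$ in six blocks of sizes $n_1,n_2,n_3,n_1,n_2,n_3$. The arcs join opposite blocks reversing the order, while the identification of opposite points joins opposite blocks preserving the order. Thus the $i$-th arc of the $j$-th family is attached only to the $(n_j+1-i)$-th arc of that family. Since $c$ is connected, it consists of one arc or of two parallel arcs. In the second case $c$ bounds a M\"obius band, which contradicts the Gauss--Bonnet formula. So $n=1$ and $c$ is one-sided.

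The complement of this arc in $T$ is an annulus. Let $\alpha$ be the geodesic homotopic to its core. Then the arcs given by $c$ and $\alpha^*$ are isotopic in $T$. The space of pairs of distinct points of a circle deformation retracts onto the opposite pairs, so we may keep the two ends opposite during the isotopy. Hence $c$ and $\alpha^*$ are homotopic in $S$, and $c=\alpha^*$.
\end{proof}

In particular $o$ is the only simple geodesic in its class. That class is dual to the orientation character, so $m$ is an invariant of $S$.

\section{the canonical triple}\label{s3}

A \emph{triple} is a set of three simple geodesics of $T$ which meet pairwise exactly once. We use the following classical facts (see \cite{B-S}, \cite{Bo}, \cite{Go}). The members of a triple represent the three nonzero classes of $H_1(T,\F_2)$. Their traces $x,y,z>2$ determine $T$ up to isometry. Since $2\cosh\frac{\ell(\partial T)}{2}=m^2+2$, Fricke's relation reads
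\begin{equation}\label{fricke}
x^2+y^2+z^2+m^2=xyz,
\end{equation}
and every solution with $x,y,z>2$ and $m>0$ occurs. Two members of a triple lie in exactly one other triple. Passing to it is called a \emph{flip}, and the flip which keeps the traces $x,y$ replaces $z$ by $xy-z$. Every interior simple geodesic of $T$ lies in a triple, and any two triples are connected by flips.

We call a triple $\alpha,\beta,\gamma$ with traces $x,y,z$ \emph{canonical} if
$$ x\leq y\leq z\leq \frac{xy}{2}. $$
The next proposition is the usual Markoff reduction.

\begin{prop}\label{reduction}
There is a canonical triple. Each of its members has the smallest trace among the simple geodesics of $T$ in its homology class.
\end{prop}

\begin{proof}
A triple minimizing $x+y+z$, suitably ordered, is canonical. Start with any canonical triple and make a sequence of flips in which no flip undoes the previous one. We claim that no flip decreases a trace. For the first flip this follows from $xy-z\geq z$, $xz-y>y$ and $yz-x>x$. Suppose that a flip keeps $q,r$ and replaces $p$ by $p'\geq p$. Then $p'\geq qr/2>\max(q,r)$. The next flip replaces, say, $q$ by $p'r-q>2p'-q>q$. This proves the claim. A flip replaces a geodesic by one in the same class, and every triple is reached by such a sequence, so the proposition follows.
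\end{proof}

We fix a canonical triple $\alpha,\beta,\gamma$ with traces $x,y,z$. By \eqref{dual}, the traces of $\alpha^*,\beta^*,\gamma^*$ are
$$ u=\frac{2x}{m}\ \leq\ v=\frac{2y}{m}\ \leq\ w=\frac{2z}{m}. $$

\begin{prop}\label{numbers}
The numbers $m,x,v$ determine $S$ up to isometry. Moreover,
\begin{align}
xvw&=u^2+v^2+w^2+4, \label{e1}\\
w^2&\leq u^2+v^2+4, \label{e2}\\
(x-2)v^2&\leq u^2+4. \label{e3}
\end{align}
\end{prop}

\begin{proof}
We have $y=mv/2$, and $z$ is the smaller root of \eqref{fricke}. So $m,x,v$ determine $T$, and hence $S$. Multiplying \eqref{fricke} by $4/m^2$ gives \eqref{e1}. Since $2w\leq xv$, the number $w$ is the smaller root of
$$ f(W)=W^2-xvW+u^2+v^2+4. $$
Therefore $w^2$ is at most the product of the roots, which is \eqref{e2}. Also $v\leq w$ implies $f(v)\geq0$, which is \eqref{e3}.
\end{proof}

\section{geodesics which are not simple}\label{s4}

\begin{prop}\label{classes}
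The smallest trace of a geodesic in each nonzero class of $H_1(S,\F_2)$ is as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
 & \multicolumn{3}{c|}{two-sided} & \multicolumn{4}{c|}{one-sided}\\ \hline
class & $[\alpha]$ & $[\beta]$ & $[\gamma]$ & $[o]$ & $[\alpha^*]$ & $[\beta^*]$ & $[\gamma^*]$\\ \hline
trace & $x$ & $y$ & $z$ & $m$ & $u$ & $v$ & $w$\\ \hline
\end{tabular}
\end{center}
\end{prop}

\begin{proof}
A shortest closed curve $c$ in a nonzero class is an odd multiple of a geodesic, so by minimality it is a geodesic. If $c$ crossed itself, it would be a product $c_1c_2$ of two loops based at the crossing. The curve $c_1c_2^{-1}$ has the same class and length, but it has corners and can be shortened. Hence $c$ is simple, and we apply Props.~\ref{simple} and \ref{reduction}.
\end{proof}

This says nothing about the zero class. On a closed orientable hyperbolic surface, a geodesic which is not simple has length greater than $4\arcsinh 1$, that is, trace greater than $6$ (Yamada \cite{Y}; see \cite[Thm.~4.2.2]{B2}). We need the same bound on $S$. It does not follow just by lifting, since a crossing may disappear in the orientation cover.

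\begin{prop}\label{six}
A two-sided geodesic $c$ of $S$ which is not simple has $t(c)>6$.
\end{prop}

\begin{proof}
We represent the isometries of $\HH$ by real matrices of determinant $\pm1$, up to sign. The trace of a geodesic is then the absolute value of the trace of a corresponding matrix. Every nontrivial orientation preserving element of $\Gamma$ has $|\tr|>2$. Every orientation reversing element is a glide reflection and has $\tr\neq0$.

Let $g,h\in\Gamma$ be glide reflections, with signs chosen so that $p=\tr g$ and $q=\tr h$ are positive. Put
$$ A=\tr(gh),\qquad B=\tr(gh^{-1}),\qquad \kappa=\tr(ghg^{-1}h^{-1})-2, $$
and $N(g,h)=\max(|A|,|B|)$. From $g-g^{-1}=p$, $h-h^{-1}=q$ and the usual formula for the trace of a commutator we get
\begin{gather}
A-B=pq,\qquad AB=p^2+q^2+4+\kappa, \label{i1}\\
\tr(g^{-2}h)=q-pB,\qquad \tr(g^2h^{-2})=2+p^2+q^2-pqB. \label{i2}
\end{gather}

\emph{Step 1: if $\kappa>0$, then $N(g,h)>6$.} When $\kappa>0$, the numbers $A$ and $B$ have the same sign. Replacing $h$ by $-h^{-1}$ changes $(A,B)$ to $(-B,-A)$, so we may assume $A>B>0$. Then $N(g,h)$ is the positive root of
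$$ N(N-pq)=p^2+q^2+4+\kappa, $$
which is strictly increasing in $q$ for fixed $p$ and $\kappa$.

The length spectrum of $S$ is discrete, so it is enough to treat a pair which minimizes $N$ among all pairs with $\kappa>0$. By symmetry let $p\leq q$. The pair $(g,g^{-2}h)$ has the same $p$ and $\kappa$. By minimality $|q-pB|\geq q$, and so $pB\geq2q$. Then \eqref{i2} gives
$$ \tr(g^2h^{-2})\leq 2+p^2-q^2\leq2. $$
The element $g^2h^{-2}$ of $\Gamma$ is nontrivial, for otherwise $g$ and $h$ would have the same axis and $\kappa=0$. Hence its trace is less than $-2$. This says that $pqB>p^2+q^2+4\geq 2pq+4$, and therefore
$$ N(g,h)=B+pq>2+\frac{4}{pq}+pq\geq6. $$

\emph{Step 2: the geodesic $c$.} A crossing divides $c$ into two loops, of lengths $a$ and $b$. They are both two-sided or both one-sided. In the first case $c$ lifts to a geodesic of the same length in the orientation cover, the lift is not simple, and Yamada's bound applies.

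In the second case, let $L,L':\R\to\HH$ be the lifts of the two branches of $c$ through a lift $P=L(0)=L'(0)$ of the crossing, parametrized by arc length in the direction of $c$. The two loops give glide reflections $g,h\in\Gamma$ with
$$ gL'(r)=L(r+a),\qquad hL(r)=L'(r+b)\qquad (r\in\R), $$
and $gh$ corresponds to $c$. The element $gh^{-1}$ moves $P$ by at most $a+b=\ell(c)$, so $t(c)=N(g,h)$.

The axis of a glide reflection contains the midpoint of the segment from any point to its image. So the axis of $g$ contains $L'(-a/2)$ and $L(a/2)$, and the axis of $h$ contains $L(-b/2)$ and $L'(b/2)$. These axes cut off isosceles triangles with apex $P$ from two opposite sectors. Thus both are perpendicular to the common bisector of the sectors, on different sides of $P$, and they are at a distance $D>0$.

Write $2g=p+\sqrt{p^2+4}\,\rho$ and $2h=q+\sqrt{q^2+4}\,\rho'$. The traceless matrices $\rho,\rho'$ represent the reflections in the two axes, so $\tr(\rho\rho')=\pm2\cosh D$. It follows that
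$$ 4AB=(p^2+4)(q^2+4)\cosh^2D-p^2q^2>4(p^2+q^2+4). $$
By \eqref{i1} we have $\kappa>0$, and Step 1 gives $t(c)>6$.
\end{proof}

Let $\tau^+$ and $\tau^-$ be the smallest entries of $\T^+(S)$ and $\T^-(S)$. Every two-sided simple geodesic has trace at least $x$. So the last two propositions give the following.

\begin{prop}\label{first}
We have $\tau^-=\min(m,u)$. If $x\leq6$ then $\tau^+=x$, and if $x>6$ then $\tau^+>6$.
\end{prop}

In particular, the list $\T^+(S)$ decides whether $x>6$ or $x\leq6$.

\section{the case $x>6$}\label{s5}

\begin{prop}\label{large}
If $x>6$, the three smallest entries of $\T^-(S)$ are $u,v,w$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{small}
v^2<\frac43,\qquad vw\leq\frac{12}{7}.
\end{equation}
By \eqref{e3} and $u\leq v$ we have $(x-3)v^2\leq4$, which gives the first inequality. For the second, put $r=w/v\geq1$. By \eqref{e1} we have $6vw<2v^2+w^2+4$, and by \eqref{e2} we have $w^2\leq2v^2+4$. That is,
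$$ vw\Bigl(6-r-\frac2r\Bigr)<4,\qquad vw\Bigl(r-\frac2r\Bigr)\leq4. $$
The first bracket is at least $7/3$ when $1\leq r\leq3$, and the second is at least $7/3$ when $r\geq3$. This proves \eqref{small}.

Let $c$ be a one-sided geodesic other than $\alpha^*$ and $\beta^*$. We must show $t(c)\geq w$. If $[c]=[\gamma^*]$, this is Prop.~\ref{classes}. Otherwise $[c]$ is $[o]$, $[\alpha^*]$ or $[\beta^*]$. Then $c$ has odd intersection number with some $\sigma\in\{\alpha^*,\beta^*\}$, so it crosses $\sigma$.

The preimage of $\sigma$ in the orientation cover is a simple geodesic of length $2\ell(\sigma)$. By the collar lemma \cite[Thm.~4.1.1]{B2}, distinct lifts of $\sigma$ to $\HH$ are at distance at least $2\omega$, where $\sinh\omega=1/\sinh\ell(\sigma)$. The axis of an element $g\in\Gamma$ corresponding to $c$ crosses a lift $L$ of $\sigma$, and it crosses the different lift $gL$ at distance $\ell(c)$ further along. So $\ell(c)\geq2\omega$. Using $t(\sigma)\leq v$ and \eqref{small}, we get
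$$ t(c)\geq\frac{2}{\sinh\ell(\sigma)}=\frac{4}{t(\sigma)\sqrt{t(\sigma)^2+4}}\geq\frac{4}{v\sqrt{v^2+4}}>\frac{\sqrt3}{v}>\frac{12}{7v}\geq w. $$
\end{proof}

\section{the case $x\leq6$}\label{s6}

Now Prop.~\ref{first} gives $x=\tau^+$. Since $mu=2x$, it also gives the unordered pair
$$ \{m,u\}=\{\tau^-,\ 2\tau^+/\tau^-\}. $$
It remains to find $v$, and to decide which member of this pair is $m$.

Let $Y$ be the surface $S$ cut along $\alpha$. It is a projective plane with two holes, and it contains $o$ and $\alpha^*$. Let $\RR^+$ and $\RR^-$ be the lists of traces of the two-sided and the one-sided geodesics of $S$ which cross $\alpha$.

\begin{prop}\label{remove}
If $x\leq6$, then $\T^+(S)$ and $\T^-(S)$ determine $\RR^+$ and $\RR^-$.
\end{prop}

\begin{proof}
Let $\sigma$ be either $o$ or $\alpha^*$. Cutting $Y$ along $\sigma$ gives a connected surface with $\chi=-1$ and three boundary components. This is a pair of pants $P_\sigma$, with boundary lengths $\ell(\alpha),\ell(\alpha),2\ell(\sigma)$. We get $Y$ back by identifying opposite points of the third component. Choosing $\sigma$ with $t(\sigma)=\tau^-$, we see that $\tau^+$ and $\tau^-$ determine $Y$ up to isometry, whichever of the two geodesics $\sigma$ is. The lists $\RR^\pm$ are obtained from $\T^\pm(S)$ by removing the traces of $\alpha$ and of the interior geodesics of $Y$.
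\end{proof}

A geodesic which crosses $\alpha$ exactly $n\geq1$ times is divided by $\alpha$ into $n$ geodesic arcs of $Y$ with ends on $\partial Y$. Let $d$ and $d^*$ be the distances from $\partial Y$ to $o$ and to $\alpha^*$, and put $\delta=\min(d,d^*)$.

\begin{prop}\label{arcs}
Every such arc has length at least $2\delta$, and at least $2d$ if it meets $o$. If $u\leq m$, then $\delta=d$. If $x\leq6$, then
\begin{equation}\label{est}
v^2\leq8\sinh^2d,\qquad e^{\delta}>\sqrt2.
\end{equation}
\end{prop}

\begin{proof}
The complement of $o\cup\alpha^*$ in $Y$ consists of two annuli, one around each component of $\partial Y$. A geodesic arc with ends on $\partial Y$ cannot be homotoped into $\partial Y$ with its ends fixed, so it does not stay in one of these annuli. Hence it meets $o$ or $\alpha^*$, which proves the first statement.

The formula for right-angled hexagons shows that the seams of $P_\sigma$ which end on the third boundary component have hyperbolic cosine $\coth\frac{\ell(\alpha)}2\coth\frac{\ell(\sigma)}2$. With $mu=2x$, this gives
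$$ \sinh^2d=\frac{u^2+4}{x^2-4},\qquad \sinh^2d^*=\frac{m^2+4}{x^2-4}. $$
So $u\leq m$ implies $\delta=d$. By \eqref{e3} we have $v^2\leq(x+2)\sinh^2d$. Finally $\sinh\delta>2/\sqrt{x^2-4}$ and $\cosh\delta>x/\sqrt{x^2-4}$, so that $e^{2\delta}>\frac{x+2}{x-2}$. For $x\leq6$ these two bounds give \eqref{est}.
\end{proof}

\begin{prop}\label{findv}
If $x\leq6$, the smallest entry of $\RR^-$ is $v$.
\end{prop}

\begin{proof}
Since $[\beta^*]\cdot[\alpha]=1$, the number $v$ occurs in $\RR^-$. Let $c$ be a one-sided geodesic crossing $\alpha$. If the number of crossings is odd, then $[c]$ is $[\beta^*]$ or $[\gamma^*]$, and $t(c)\geq v$ by Prop.~\ref{classes}. Otherwise $c$ has at least two arcs. One of them meets $o$, because $c$ is one-sided. By Prop.~\ref{arcs} we have $\ell(c)\geq2d+2\delta$, and so
$$ t(c)\geq2\sinh(d+\delta)\geq2e^{\delta}\sinh d>2\sqrt2\,\sinh d\geq v. $$
\end{proof}

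\begin{prop}\label{findm}
If $x\leq6$, then $m=\tau^-$ if and only if $\tau^-v/2$ occurs in $\RR^+$.
\end{prop}

\begin{proof}
If $m=\tau^-$, then $\tau^-v/2=y$ is the trace of $\beta$, which crosses $\alpha$.

Suppose $m\neq\tau^-$, so that $\tau^-=u<m$ and $\delta=d$. Let $c$ be a two-sided geodesic crossing $\alpha$. If the number of crossings is odd, then $[c]$ is $[\beta]$ or $[\gamma]$, and Prop.~\ref{classes} gives $t(c)\geq y=mv/2>uv/2$. Otherwise $c$ has at least two arcs, so $\ell(c)\geq4d$. By \eqref{est} and $u\leq v$,
$$ t(c)\geq2\cosh2d=2+4\sinh^2d\geq2+\frac{v^2}{2}>\frac{uv}{2}. $$
Thus every entry of $\RR^+$ is greater than $\tau^-v/2$.
\end{proof}

\begin{obs}
The last test cannot be omitted. The two solutions
$$ (m;x,y,z)=\Bigl(\tfrac{12}{5};\,3,\tfrac{18}{5},\tfrac{21}{5}\Bigr),\qquad (m;x,y,z)=\Bigl(\tfrac52;\,3,\tfrac{15}{4},\tfrac{45-\sqrt{149}}{8}\Bigr) $$
of \eqref{fricke} are canonical. They give non-isometric surfaces, both with $x=3$, $\{m,u\}=\{\frac{12}{5},\frac52\}$ and $v=3$.
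\end{obs}

\section{the reconstruction and the main theorem}\label{s7}

\begin{teo}\label{lists}
Let $S,S'$ be closed hyperbolic surfaces with $\chi=-1$. Then $S\simeq S'$ if and only if $\T^+(S)=\T^+(S')$ and $\T^-(S)=\T^-(S')$.
\end{teo}

\begin{proof}
By Prop.~\ref{numbers}, it is enough to compute $m,x,v$ from the two lists. By Prop.~\ref{first} there are two cases.
\begin{itemize}
\item[1)] $\tau^+>6$. Then $u,v,w$ are the three smallest entries of $\T^-(S)$, by Prop.~\ref{large}. Equation \eqref{e1} gives $x$, and $m=2x/u$.
\item[2)] $\tau^+\leq6$. Then $x=\tau^+$, the lists $\RR^\pm$ are known by Prop.~\ref{remove}, and $v=\min\RR^-$ by Prop.~\ref{findv}. By Prop.~\ref{findm}, $m=\tau^-$ if $\tau^-v/2$ occurs in $\RR^+$, and $m=2x/\tau^-$ otherwise. \qedhere
\end{itemize}
\end{proof}

Doyle and Rossetti \cite[Thm.~1 and \S4]{D-R} proved the following. If two closed hyperbolic surfaces, orientable or not, have the same Laplace spectrum, then for every length they have the same number of primitive orientation preserving closed geodesics of that length, and the same number of primitive orientation reversing ones. In our notation, the Laplace spectrum determines $\T^+$ and $\T^-$.

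\begin{teo}\label{main}
Let $S$ be a closed hyperbolic surface with $\chi(S)=-1$. Every closed Riemannian manifold $M$ with the same Laplace spectrum as $S$ is isometric to $S$.
\end{teo}

\begin{proof}
The eigenvalue $0$ is simple, so $M$ is connected, and $\dim M=2$ by Weyl's law. Let $K$ be the curvature of $M$. The first three heat invariants of a closed surface are nonzero multiples of the area, $\int K$ and $\int K^2$ (see \cite{B-G-M}). So these three numbers are $2\pi$, $-2\pi$ and $2\pi$, as they are for $S$. Hence $\int_M(K+1)^2=0$, and $M$ is a hyperbolic surface with $\chi=-1$. By the theorem of Doyle and Rossetti $\T^\pm(M)=\T^\pm(S)$, and Thm.~\ref{lists} applies.
\end{proof}

The reconstruction reads only a finite part of the lists, which we can bound explicitly.

\begin{prop}\label{effective}
Let $S,S'$ be closed hyperbolic surfaces with $\chi=-1$. Let $\varepsilon$ be the length of the shortest geodesic of $S$, and put $C=\max(6,48/\varepsilon^2)$. If $\T^+(S)$ agrees with $\T^+(S')$ and $\T^-(S)$ agrees with $\T^-(S')$ in the entries $\leq C$, then $S\simeq S'$.
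\end{prop}

\begin{proof}
We check that the procedure in Thm.~\ref{lists}, applied to $S$, only reads entries $\leq C$. It then gives the same result for $S'$. In case 1), \eqref{e2} and \eqref{small} give $w^2<20/3$, so $w<6$. In case 2) we have
$$ \varepsilon\leq\tau^-\leq\sqrt{mu}=\sqrt{2x}\leq\sqrt{12},\qquad u=\frac{2x}{m}\leq\frac{12}{\varepsilon},\qquad x-2\geq\frac{\varepsilon^2}{4}. $$
Hence $u^2+4\leq192/\varepsilon^2$, and \eqref{e3} gives $v^2\leq768/\varepsilon^4$. Therefore both $v$ and $\tau^-v/2$ are at most $48/\varepsilon^2$.
\end{proof}

\section{the length spectrum}\label{s8}

The \emph{length spectrum} of a surface is the list of the lengths of all its geodesics, with no record of which ones are one-sided. This is the invariant used in \cite{H} and \cite{B-S}. The next proposition is a standard consequence of the trace formula; compare \cite{K} for higher dimensions.

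\begin{prop}\label{length}
The length spectrum of a closed hyperbolic surface, orientable or not, determines its Laplace spectrum.
\end{prop}

\begin{proof}
Put $\eta(c)=1$ if $c$ is two-sided and $\eta(c)=-1$ if $c$ is one-sided. For $\operatorname{Re}s>1$ consider the absolutely convergent sums over the geodesics
$$ F(s)=2\sum_c\sum_{n\geq1}\frac{\ell(c)\,e^{-ns\ell(c)}}{1-\eta(c)^ne^{-n\ell(c)}},\qquad G(s)=2\sum_c\sum_{n\geq1}\ell(c)\,e^{-ns\ell(c)}. $$
The Selberg trace formula holds without orientability, with $\cosh$ in place of $\sinh$ in the terms of the orientation reversing elements (\cite{BB}; see \cite[\S3]{D-R}). Applied to a difference of two resolvents, it gives
$$ \frac{F(s)}{2s-1}=\sum_{j\geq0}\Bigl(\frac{1}{\lambda_j+s(s-1)}-\frac{1}{\lambda_j+2}\Bigr)+E(s), $$
where the $\lambda_j$ are the Laplace eigenvalues and $E$ is holomorphic for $\operatorname{Re}s>0$. So $F$ extends meromorphically to this half plane. Its poles there are the points $s$ for which $s(1-s)$ is an eigenvalue. The residue is the multiplicity of that eigenvalue, doubled when $s=\frac12$. Every eigenvalue gives such a pole with $\operatorname{Re}s\geq\frac12$.

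The series $F(s)-G(s)$ is dominated termwise by a constant times $G(\operatorname{Re}s+1)$, so it is holomorphic for $\operatorname{Re}s>0$. Hence $G$ extends to this half plane with the same poles and residues as $F$. Since $G$ depends only on the length spectrum, the proposition follows.
\end{proof}

Together with Thm.~\ref{main}, this gives the analogue for a closed surface of the theorem of Buser and Semmler.

\begin{teo}
Let $S$ be a closed hyperbolic surface with $\chi(S)=-1$. Every closed hyperbolic surface with the same length spectrum as $S$ is isometric to $S$.
\end{teo}

\end{document}
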